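\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\CC}{\mathfrak C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}

\title{Inverse Spectral Problems for Collapsing Manifolds:\\
Logarithmic Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

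\begin{document}
\maketitle

\begin{abstract}
We study how accurately a closed Riemannian manifold is determined by its heat
kernel on a small ball. For manifolds with bounded diameter and sectional
curvature, and for their collapsed limits, we prove that an error $\delta$ in
the data causes an error of at most $C|\log\delta|^{-\alpha}$ in the measured
Gromov--Hausdorff distance, where $\alpha>0$ depends only on the dimension.
This rate is optimal up to the value of $\alpha$. Previously no rate was known
in this class, and the best rate without collapse was doubly logarithmic. The
main step is a unique continuation estimate for waves whose constants grow only
polynomially as the light cone is approached.
\end{abstract}

\section{Introduction}

\subsection{The stability problem for collapsing manifolds}

Let $(M,p)$ be a closed connected Riemannian manifold of dimension $n\ge2$ with
a base point. Let $\mu$ be its volume measure, normalized to have total mass
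one. We write $\Delta=-\dv\nabla$, and $H(x,y,t)$ for the kernel of
$e^{-t\Delta}$ with respect to $\mu$. In its interior form, Gel'fand's inverse
problem \cite{Gel} asks for the recovery of $M$ from the values of $H$ at points
near $p$. Uniqueness follows from the boundary control method of Belishev and
Kurylev \cite{Bel,BK} and Tataru's unique continuation theorem \cite{Tat}; see
\cite{KKL}. This paper deals with the following question.

\begin{problem}\label{prob}
Suppose that the local heat kernels of two manifolds with bounded diameter and
sectional curvature differ by at most $\delta$. How far apart can the manifolds
be?
\end{problem}

Under a lower bound on the injectivity radius, the manifold depends
continuously on the data \cite{AKKLT}. Bosi, Kurylev and Lassas \cite{BKL}
obtained the rate $(\log|\log\delta|)^{-\alpha}$ for spectral data, assuming
also bounds on three derivatives of the Ricci tensor, and left open whether the
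double logarithm is optimal. The same rate is known for manifolds with boundary
\cite{BILL} and for Schr\"odinger operators \cite{Lu}. Instability results for
related problems \cite{Man,BLOS} exclude only rates better than a single
logarithm.

Without a bound on the injectivity radius the manifolds may collapse to
singular spaces of lower dimension. Kurylev, Lassas, Lu and Yamaguchi
\cite{KLLY} proved uniqueness for these limit spaces. They deduced by
compactness that the distance in Problem \ref{prob} tends to zero with
$\delta$, with no rate. When the limit is an orbifold of dimension $n-1$, a
triple logarithmic estimate away from the singular set is proved in \cite{LLY},
with constants that depend on the orbifold. Honda and Lu \cite{HL} recently
extended uniqueness to RCD spaces with a Lipschitz Riemannian regular set. They
obtained continuity, again with no rate, for non-collapsed manifolds with
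bounded Ricci curvature.

The second logarithm comes from unique continuation for the wave equation. At a
fixed distance $\e$ from the light cone this has logarithmic stability
\cite{BKL,LL}. The boundary control method requires $\e\to0$, and the known
constants are exponential in a power of $1/\e$. Filippas and Oksanen \cite{FO1}
obtained the constant $\e^{-C/\e^4}$ in Euclidean space. This gave them a doubly
logarithmic estimate up to the cone, and they asked whether that is optimal. In
\cite{FO2} they related such constants to the stability of an inverse problem.

We work in the class $\CC=\CC(n,\Lambda,R,D)$ of pointed closed connected
$n$-manifolds with
\begin{equation}\label{class}
\sec(M)\ge-\Lambda^2,\qquad \operatorname{conj}(M)\ge R,\qquad \diam(M)\le D.
\end{equation}
Here $\Lambda,R,D>0$, and $\operatorname{conj}$ is the conjugate radius. The
bound $|\sec|\le\Lambda^2$ implies $\operatorname{conj}\ge\pi/\Lambda$. So $\CC$
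with $R=\pi/\Lambda$ contains the class considered in \cite{KLLY}. We use the
distance of that paper.

\begin{definition}\label{def-d}
Let $(X,p,\mu)$ and $(X',p',\mu')$ be pointed compact metric spaces with
probability measures. Call a measurable map $\psi:X\to X'$ \emph{$\e$-good} if
it changes distances by less than $\e$, its image is $\e$-dense,
$d(\psi(p),p')<\e$, and
\[
\mu(\psi^{-1}(A'))<\mu'((A')^\e)+\e\quad\text{for all Borel }A'\subset X'.
\]
Here $(A')^\e$ is the $\e$-neighborhood of $A'$. The distance $d_{pmGH}(X,X')$
is the infimum of the $\e$ for which $\e$-good maps exist in both directions.
\end{definition}

Let $\overline\CC$ be the closure of $\CC$. Each space in $\overline\CC$ has a
heat kernel, and heat kernels converge pointwise along convergent sequences
\cite{Ding,AHT}.

\subsection{Main results}

Our first result answers Problem \ref{prob}.

\begin{theorem}\label{main}
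There are $\alpha=\alpha(n)>0$ and $C=C(n,\Lambda,R,D)$ with the following
property. Let $0<r_0\le1$, $0<\delta\le1/2$ and
$(X,p,\mu),(X',p',\mu')\in\overline\CC$. Let $(z_i,z_i')\in X\times X'$ be
finitely many pairs of points, with $(z_0,z_0')=(p,p')$, and let $t_l$ be
finitely many positive times. Assume that every point of $B(p,r_0)$, of
$B'(p',r_0)$ and of $(\delta,1)$ is at distance less than $\delta$ from one of
the $z_i$, the $z_i'$ and the $t_l$, respectively. If
\begin{equation}\label{data}
|H(z_i,z_j,t_l)-H'(z_i',z_j',t_l)|<\delta\quad\text{for all }i,j,l,
\end{equation}
then
\begin{equation}\label{mainest}
d_{pmGH}(X,X')\le C\,r_0^{-1/2}\,|\log\delta|^{-\alpha}.
\end{equation}
\end{theorem}

Thus the unspecified modulus of continuity in \cite[Theorem 1.5]{KLLY} may be
taken to be $C|\log\delta|^{-\alpha}$, and no upper curvature bound is needed
beyond the bound on the conjugate radius. Letting $\delta\to0$ gives uniqueness
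in $\overline\CC$. The theorem also applies to spectral data.

\begin{corollary}\label{spec}
Let $M,M'\in\CC$, and let $z_i,z_i'$ be as in Theorem \ref{main}. Suppose that
$M$ and $M'$ have orthonormal eigenbases $\phi_j,\phi_j'$, with eigenvalues in
increasing order, such that $|\lambda_j-\lambda_j'|<\delta$ and
$|\phi_j(z_i)-\phi_j'(z_i')|<\delta$ for all $i$ and all $j\le1/\delta$. Then
\eqref{mainest} holds.
\end{corollary}

The logarithm cannot be removed, and necessarily $\alpha\le2$.

\begin{theorem}\label{sharp}
Let $n\ge2$ and $0<r_0\le D/4$. There is $c>0$ such that for every small
$\delta$ there are flat $n$-tori $M,M'$ of diameter at most $D$, and a bijection
$z\mapsto z'$ of $B(p,r_0)$ onto $B'(p',r_0)$ taking $p$ to $p'$, for which
\[
\sup_{z,w\in B(p,r_0),\ t>0}|H(z,w,t)-H'(z',w',t)|<\delta,\qquad
d_{pmGH}(M,M')\ge c|\log\delta|^{-2}.
\]
\end{theorem}

We do not determine the best value of $\alpha$. The classes treated in
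\cite{HL} and here do not contain each other, and stability under a lower Ricci
bound alone remains open.

To state the unique continuation estimate, call $u$ an \emph{admissible wave} if
it is a smooth real solution of $\p_t^2u+\Delta u=0$ on $\R\times M$ with
\[
|\p_t^ju|+|\nabla\p_t^ju|\le1,\qquad j=0,1,2.
\]
For $\tau>0$ put
\begin{equation}\label{gauss}
u^\tau(t,x)=(4\pi\tau)^{-1/2}\int_\R e^{-(t-s)^2/4\tau}u(s,x)\,ds .
\end{equation}

\begin{theorem}\label{uc}
There is an integer $a=a(n)\ge2$, and for each $T_0>0$ there is
$C=C(n,\Lambda,R,T_0)$, with the following property. Let $M$ be a complete
connected $n$-manifold with $\sec\ge-\Lambda^2$ and $\operatorname{conj}\ge R$.
Let $0<\e<T\le T_0$, $\e\le1$ and $0<\delta<1$. If $u$ is an admissible wave and
$|u|\le\delta$ on $(-T,T)\times B(p,\e)$, then
\begin{equation}\label{ucest}
|u^\tau(t,x)|\le2\exp\Big(-\frac{\e^a}{C\tau}\Big)
\quad\text{whenever}\quad |t|+d(p,x)\le T-\e,\quad
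\tau\ge\frac{C\e^{-a}}{|\log\delta|}.
\end{equation}
If the hypotheses hold with $\e=|\log\delta|^{-1/(2a+2)}$, then
$|u|\le C|\log\delta|^{-1/(2a+2)}$ on the whole double cone $|t|+d(p,x)\le T$.
\end{theorem}

For admissible waves, therefore, one logarithm suffices up to the light cone.
The estimates of \cite{FO1} are in a different setting: they use $H^1$ norms and
allow a potential and a source.

\subsection{Plan of the paper}

Section \ref{s2} collects geometric facts. As in \cite{Fuk,KLLY}, we deal with
collapse by lifting to tangent spaces.

Theorem \ref{uc} is proved in Section \ref{s3}. The Gaussian regularization in
time goes back to Robbiano \cite{Rob} and Tataru \cite{Tat}. From \cite{LL,BKL}
we take the idea of iterating exponential bounds on the regularized wave. The
new ingredient is Proposition \ref{front}, a local step across a timelike
surface whose constants stay bounded as the surface becomes characteristic. It
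allows us to come within $\e$ of the cone in $O(\log(1/\e))$ steps, each of
which loses only a constant factor.

In Section \ref{s4} we use the data to build a contraction
$L^2(M)\to L^2(M')$ that almost preserves the observed waves. This rests on the
basic observation of the boundary control method, that the data determine inner
products of solutions. In Section \ref{s5} we show that the smoothed kernel of
this operator concentrates on the graph of an almost isometry. Points are
identified by their distances to the observation set, as in \cite{KKL}, and
distances are read from the short-time behavior of $H$, as in \cite{HL}.
Section \ref{s6} contains the proof of Theorem \ref{sharp}.

\section{Geometric preliminaries}\label{s2}

\subsection{Lifted balls}

Put $h_0=\frac1{20}\min(1,R,1/\Lambda)$. Let $q\in M$ and $0<h\le h_0$, and
multiply all distances by $1/h$. The \emph{lifted ball at scale $h$} is
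$\tilde B=\{\xi\in T_qM:|\xi|<10\}$, with the metric pulled back by $\exp_q$. We
write $r=|\xi|$, and we normalize the volume of $\tilde B$ so that $\{r<4\}$ has
volume one. Functions on $M$ are lifted to $\tilde B$ without change of
notation. If time is rescaled by the same factor, admissible waves remain
admissible.

\begin{lemma}\label{lift}
\begin{enumerate}
\item[(1)] On $\tilde B\setminus\{0\}$ we have $|\nabla r|=1$ and
$|\Hess r|\le2/r$.
\item[(2)] Let $r(\xi_0)=2$ and $0<b\le1$. If $f$ is $A$-Lipschitz on
$B(\xi_0,b)$ and $|f(\xi_0)|\le A$, then
\[
|f(\xi_0)|^{n+2}\le C(n,b)A^n\|f\|_{L^2(B(\xi_0,b))}^2 .
\]
The same holds on $\R\times\tilde B$ at $(0,\xi_0)$, with $n+1$ in place of $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
After rescaling, $\sec\ge-\lambda^2$ with $\lambda=1/20$, and
$\operatorname{conj}\ge20$. Let $e$ be a parallel unit normal field along a
radial geodesic, and put $y=\Hess r(e,e)$. The Riccati equation gives
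$y'+y^2\le\lambda^2$ on $(0,20)$. Since $y$ is finite on this interval,
comparison with the solutions of $y'+y^2=\lambda^2$ yields
\[
-\lambda\coth\lambda(20-r)\le y(r)\le\lambda\coth\lambda r .
\]
For $r<10$ this proves (1).

The ball $B(\xi_0,6)$ is relatively compact in $\tilde B$ and contains
$\{r<4\}$. By the Bishop--Gromov inequality, $B(\xi_0,s)$ has volume at least
$c(n)s^n$ for $s\le1$. On the ball of radius $s=b|f(\xi_0)|/2A$ we have
$|f|\ge|f(\xi_0)|/2$. This proves (2), and the product case is the same.
\end{proof}

\subsection{Heat kernels and distances}

In the rest of this section $M\in\CC$, and constants depend on $n,\Lambda,D$.
Write $k_x^t=H(\cdot,x,t)$. The Bishop--Gromov inequality gives
$\mu(B(x,s))\ge cs^n$ for $s\le1$. For $0<t\le2$, the Gaussian bound of
\cite{LY} and the gradient bound \cite[Theorem 4.7.2]{BGL} give
\begin{equation}\label{upper}
H(x,y,t)\le Ct^{-n/2}e^{-d(x,y)^2/5t},\qquad
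\|\nabla e^{-t\Delta}f\|_\infty\le Ct^{-1/2}\|f\|_\infty .
\end{equation}
Together with the spectral theorem, these have two consequences. First,
$|\p_tH|\le Ct^{-n/2-1}$. Second, for real $f\in L^2(M)$, the wave
$(s,x)\mapsto\cos(s\sqrt\Delta)e^{-t\Delta}f(x)$ is admissible after division by
$Ct^{-n-2}\|f\|_2$.

The Harnack inequality of \cite{LY} states that a positive solution $v$ of the
heat equation satisfies, for $1<\gamma\le2$ and $0<t_1<t_2$,
\begin{equation}\label{harnack}
v(x,t_1)\le v(y,t_2)\Big(\frac{t_2}{t_1}\Big)^{n\gamma/2}
\exp\Big(\frac{\gamma\,d(x,y)^2}{4(t_2-t_1)}+\frac{C(t_2-t_1)}{\gamma-1}\Big).
\end{equation}
We also use finite propagation speed: $\cos(s\sqrt\Delta)$ enlarges supports by
at most $|s|$. Averaging in $s$ against a Gaussian gives the Davies--Gaffney
bound
\[
|\langle e^{-t\Delta}f,g\rangle|\le e^{-d^2/4t}\|f\|_2\|g\|_2,
\]
where $d$ is the distance between the supports of $f$ and $g$.

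\begin{lemma}\label{dist}
Put $C_1=2D+3$ and fix $C_0>0$. The following holds for all sufficiently small
$\e$. If $M,M'\in\CC$, $\e^3\le s\le2\e^3$, and
\[
H'(x',y',s)\le\e^{-C_0}\big(H(x,y,\e^3)+e^{-\e^{-4}}\big),
\]
then $d(x,y)\le d'(x',y')+C_1\e$.
\end{lemma}

\begin{proof}
Write $d=d(x,y)$ and $d'=d'(x',y')$. The constant eigenfunction gives
$H'(x',x',\e s)\ge1$. By \eqref{harnack} with $\gamma=1+\e$, $t_1=\e s$ and
$t_2=s$,
\[
H'(x',y',s)\ge c\,\e^n\exp\big(-(d'+2D\e)^2/4\e^3\big).
\]
Next, with $t=\e^6$ we have
$H(x,y,\e^3)=\langle e^{-(\e^3-2t)\Delta}k_x^t,k_y^t\rangle$. Cut $k_x^t$ and
$k_y^t$ off to the $\e$-balls about $x$ and $y$. By \eqref{upper} the error is
at most $\e^{-C}e^{-\e^{-4}/5}$. For small $\e$ we have
$e^{-\e^{-4}/5}\le e^{-D^2/4\e^3}$, so the Davies--Gaffney bound gives
\[
H(x,y,\e^3)+e^{-\e^{-4}}\le\e^{-C}\exp\big(-(d-2\e)_+^2/4\e^3\big).
\]
Hence $(d-2\e)_+^2\le(d'+2D\e)^2+C\e^3\log(1/\e)$. The last term is at most
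$\e^2$ when $\e$ is small.
\end{proof}

\begin{lemma}\label{inj}
Let $0<r_0\le1$. If $|d(x,z)-d(y,z)|\le\e$ for all $z$ with $d(p,z)\le r_0/2$,
then $d(x,y)\le C(\e/r_0)^{1/2}$.
\end{lemma}

\begin{proof}
We may assume $\e\le r_0$. If $d(p,x)\le r_0/2$, take $z=x$. Otherwise take $z$
on a shortest path from $p$ to $x$ with $d(p,z)=s_1:=r_0/2$, and put
$s_2=d(z,x)$. Let $f_y=\cosh(\Lambda d(y,\cdot))$. Toponogov's theorem gives
\[
\sinh(\Lambda s_1)f_y(x)\le\sinh(\Lambda(s_1+s_2))f_y(z)-\sinh(\Lambda s_2)f_y(p).
\]
Equality holds when $y$ is replaced by $x$. Subtracting the two relations, we
get $\sinh(\Lambda s_1)(f_y(x)-1)\le C\e$, and the claim follows.
\end{proof}

\section{Unique continuation up to the light cone}\label{s3}

If $u$ is an admissible wave, then so is $u^\tau$. Moreover
$(u^\tau)^{\tau'}=u^{\tau+\tau'}$ and $|u^\tau-u|\le\tau$. The function $u^\tau$
is entire in $t$. If $|u(\cdot,x)|\le\delta$ on $(t-L,t+L)$, then \eqref{gauss}
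gives
\begin{equation}\label{tail}
|u^\tau(t+is,x)|\le e^{s^2/4\tau}\big(\delta+e^{-L^2/4\tau}\big).
\end{equation}
Since $|u^\tau|\le1$ for real times, constant factors can be removed by the
inequality
\begin{equation}\label{pref}
\min(1,Ce^{-y})\le2e^{-cy},\qquad C\ge2,\quad c=\log2/\log C .
\end{equation}

\subsection{Almost characteristic fronts}

In the next proposition $\eta$ measures how far the surface $t=Y(r)$ is from
being characteristic. The constants do not depend on $\eta$.

\begin{proposition}\label{front}
For $K\ge1$ there are $g\in(0,1/4)$ and $c>0$, depending only on $n$ and $K$,
with the following property. Let $0<h\le h_0$, $d(q,x_0)=2h$, $0<\eta\le K$,
$L=\eta h$ and $N>0$. Let $Y\in C^\infty([h,3h])$ satisfy
\[
\eta/K\le-Y'-1\le K\eta,\qquad |Y''|\le K\eta/h .
\]
Let $u$ be an admissible wave such that, for $\xi\in T_qM$,
\[
|u(t,\exp_q\xi)|\le2e^{-N}\quad\text{if}\quad h<|\xi|<3h,\quad
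Y(|\xi|)-L\le t\le Y(|\xi|).
\]
Then $|u^\tau(t,x_0)|\le2e^{-cL^2/\tau}$ for $|t-Y(2h)|\le gL$ and
$\tau\ge L^2/N$.
\end{proposition}

We work on the lifted ball at scale $h$, so that $h=1$ and $L=\eta$. Norms and
inner products are those of $L^2(\Omega)$, where $\Omega=\{|r-2|<1/2\}$, unless
another set is indicated. We first prove an estimate by the commutator
computation familiar from Carleman inequalities. Only an upper bound on the
commutator is needed, and not its sign.

\begin{lemma}\label{normal}
Let $0<\eta\le K$, $\sigma\ge1$ and $Q=\eta\Delta+\beta(r)\p_r+\nu(r)+\nu_0(\xi)$,
with complex coefficients satisfying
\[
|\beta|+|\beta'|+|\nu_0|\le K_1\sigma,\qquad |\nu|+|\nu'|\le K_1\sigma^2,\qquad
|\re\beta|\ge\sigma/2
\]
on $\Omega$. Then the formal adjoint $Q^*$ satisfies
\[
\|Q^*V\|\le C(n,K,K_1)\big(\|QV\|+\sigma^{3/2}\|V\|\big),\qquad
V\in C_c^\infty(\Omega).
\]
\end{lemma}

\begin{proof}
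Write $\beta=\beta_1+i\beta_2$ and $\nu=\nu_1+i\nu_2$, and put
\[
S=\eta\Delta+i\beta_2\p_r+\nu_1,\qquad B=\beta_1\p_r+i\nu_2,\qquad
\mathcal X=\|SV\|+\|BV\| .
\]
Since $\dv\nabla r$ is bounded, $Q-(S+B)$ and $Q^*-(S-B)$ are multiplications by
functions of size $O(\sigma)$. So it is enough to prove that
$\mathcal X\le C(\|(S+B)V\|+\sigma^{3/2}\|V\|)$.

From the definition of $B$, and then from that of $S$ paired with $V$, we get
\begin{equation}\label{aux}
\|\p_rV\|\le C\big(\mathcal X/\sigma+\sigma\|V\|\big),\qquad
\eta\|\nabla V\|^2\le C\big(\mathcal X\|V\|+\sigma^2\|V\|^2\big).
\end{equation}
The product $2\re\langle SV,BV\rangle$ consists of six terms. The vector field
$\mathbf b=\beta_1\nabla r$ satisfies $|\nabla\mathbf b|\le C\sigma$ by Lemma
\ref{lift}. Integration by parts gives
\[
2\re\langle\eta\Delta V,\beta_1\p_rV\rangle
=\eta\int\Big(2\re\,\nabla\mathbf b(\nabla V,\nabla\bar V)
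-(\dv\mathbf b)|\nabla V|^2\Big)=O\big(\sigma\eta\|\nabla V\|^2\big)
\]
and
\[
2\re\langle\eta\Delta V,i\nu_2V\rangle=2\eta\re\langle\p_rV,i\nu_2'V\rangle
=O\big(\sigma^2\|\p_rV\|\|V\|\big).
\]
Two further terms add up to
\[
2\re\langle i\beta_2\p_rV,i\nu_2V\rangle+2\re\langle\nu_1V,\beta_1\p_rV\rangle
=\int(\beta_2\nu_2+\beta_1\nu_1)\,\p_r|V|^2=O\big(\sigma^3\|V\|^2\big).
\]
The remaining two, $2\re\langle i\beta_2\p_rV,\beta_1\p_rV\rangle$ and
$2\re\langle\nu_1V,i\nu_2V\rangle$, vanish. By \eqref{aux},
\[
\tfrac12\mathcal X^2\le\|SV\|^2+\|BV\|^2
\le\|(S+B)V\|^2+C\big(\sigma\mathcal X\|V\|+\sigma^3\|V\|^2\big).
\]
This implies the required bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{front}]
All constants depend only on $n$ and $K$.

\medskip\noindent\emph{Step 1. The Laplace transform.}
For $s\in\R$ and $1<r<3$ put $U(s,\xi)=u(Y(r)+\eta s,\xi)$. The wave equation
becomes
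\begin{equation}\label{Ueq}
\eta\Delta U+A\,\p_sU-E\,\p_s^2U=0,\qquad
A=2Y'\p_r+\dv\nabla Y,\qquad E=\frac{(Y')^2-1}{\eta}.
\end{equation}
The operator $A$ is antisymmetric and has bounded coefficients. Also
\[
1\le|Y'|\le1+K^2,\qquad E\ge2/K,\qquad |E|+|E'|\le C .
\]
Since $u$ is admissible, $|U|\le1$, $|\nabla U|\le C$ and
$|A\p_sU|+|\p_s^2U|\le C\eta$. Hence $|\Delta U|\le C$ by \eqref{Ueq}. For
$-1\le s\le0$ we have $|U|\le2e^{-N}$. Integrating $U\Delta U$ against a radial
cutoff function that equals one on $\Omega$, we obtain
\begin{equation}\label{small}
\|U(s)\|+\|\nabla U(s)\|\le Ce^{-N/2},\qquad -1\le s\le0 .
\end{equation}

Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on
$[-\frac12,\frac12]$. Define the entire function
\[
v(\kappa)=\int\chi(s)e^{-\kappa s}U(s)\,ds .
\]
With $P_\kappa=\eta\Delta+\kappa A-\kappa^2E$, equation \eqref{Ueq} gives
\[
P_\kappa v(\kappa)=G(\kappa):=
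\int e^{-\kappa s}\big(\chi'AU+(\chi''-2\kappa\chi')EU\big)\,ds .
\]
The last integrand is supported in $\frac12\le|s|\le1$. Using \eqref{small} for
negative $s$, we find that for $0\le\re\kappa\le N/4$ and $j=0,1$,
\begin{equation}\label{vG}
\|\p_\kappa^jv\|+\|\nabla\p_\kappa^jv\|\le C,\qquad
\|\p_\kappa^jG\|\le C(1+|\kappa|)e^{-\re\kappa/2}.
\end{equation}

\medskip\noindent\emph{Step 2. Exponential decay of $v$.}
We claim that there are $\lambda,b\in(0,1/4)$ and $\sigma_0\ge1$ such that, with
$\Omega_b=\{|r-2|<b\}$,
\begin{equation}\label{decay}
\|v(\sigma+i\omega)\|_{L^2(\Omega_b)}\le e^{-\lambda\sigma}
\quad\text{for}\quad\sigma_0\le\sigma\le N/6,\quad|\omega|\le2\sigma .
\end{equation}

Let $\kappa_0=\sigma+i\omega$, and let $\kappa$ range over the disc
$\mathbb D=\{|\kappa-\kappa_0|\le\sigma/2\}$. On this disc
$\sigma/2\le\re\kappa\le N/4$ and $|\kappa|\le3\sigma$. Put $\gamma=1/(4K^3)$
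and $\varphi=\gamma\sigma(r-2)^2$. Fix a cutoff function $\zeta(r)$, compactly
supported in $\Omega$, that equals one for $|r-2|\le\frac14$. Set
\[
V(\kappa)=\zeta e^{-\varphi}v(\kappa),\qquad
Q_\kappa=e^{-\varphi}P_\kappa e^{\varphi},\qquad F(\kappa)=Q_\kappa V(\kappa).
\]
Then $F=\zeta e^{-\varphi}G+e^{-\varphi}[P_\kappa,\zeta]v$. On the support of
$\zeta'$ we have $\varphi\ge\gamma\sigma/16$. So \eqref{vG} gives
\begin{equation}\label{VF}
\|V\|\le C,\qquad \|F\|+\|\p_\kappa F\|\le C\sigma e^{-\gamma\sigma/16}.
\end{equation}
The operator $Q_\kappa$ has the form in Lemma \ref{normal}, with
\[
\beta=2\kappa Y'-2\eta\varphi',\qquad
\nu=-\kappa^2E+2\kappa Y'\varphi'-\eta(\varphi')^2,\qquad
\nu_0=\kappa\dv\nabla Y-\eta\dv\nabla\varphi .
\]
The hypotheses of that lemma hold, because $|\varphi'|\le\gamma\sigma$ on
$\Omega$ and therefore $|\re\beta|\ge\sigma-2K\gamma\sigma\ge\sigma/2$. Moreover
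$\p_\kappa Q_\kappa=A+2Y'\varphi'-2\kappa E$. As $A$ is antisymmetric,
\begin{equation}\label{nonchar}
-\re\langle(\p_\kappa Q_\kappa)V,V\rangle
\ge\Big(\frac{2\sigma}K-2(1+K^2)\gamma\sigma\Big)\|V\|^2\ge\frac\sigma K\|V\|^2 .
\end{equation}

Let $0<\vartheta\le\gamma/4$ be a constant to be chosen, and suppose that
$\|V(\kappa_0)\|\ge e^{-\vartheta\sigma/8}$. Consider
\[
\Psi(\kappa)=\log\|V(\kappa)\|-\vartheta|\kappa-\kappa_0|^2/\sigma .
\]
On $\p\mathbb D$ we have $\Psi\le C-\vartheta\sigma/4$. Thus, if $\sigma$ is
large in terms of $\vartheta$, the function $\Psi$ attains its maximum at an
interior point $\kappa_1$. At that point
\begin{equation}\label{Vlow}
\|V\|\ge e^{-\vartheta\sigma/8}\ge e^{-\gamma\sigma/32}.
\end{equation}
Write $\p_\kappa V=\varsigma V+V_\perp$ at $\kappa_1$, where
$\varsigma\in\mathbb C$ and $V_\perp\perp V$. Since $V$ is holomorphic, the
gradient of $\log\|V\|$ in the $\kappa$-plane has length $|\varsigma|$, and
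\[
4\p_\kappa\p_{\bar\kappa}\log\|V\|=2\|V_\perp\|^2/\|V\|^2 .
\]
The first and second order conditions for a maximum therefore give
\[
|\varsigma|\le\vartheta,\qquad \|V_\perp\|^2\le2\vartheta\sigma^{-1}\|V\|^2 .
\]
Differentiating $Q_\kappa V=F$, we obtain
\[
(\p_\kappa Q_\kappa)V=\p_\kappa F-\varsigma F-Q_\kappa V_\perp .
\]
We pair this with $V$ and use \eqref{nonchar}, then Lemma \ref{normal},
\eqref{VF} and \eqref{Vlow}. This gives
\[
\frac\sigma K\|V\|^2\le\big(\|\p_\kappa F\|+\|F\|\big)\|V\|
+\|V_\perp\|\,\|Q_\kappa^*V\|
\le C\big(e^{-\gamma\sigma/32}+\sqrt\vartheta\big)\sigma\|V\|^2,
\]
where $C$ does not depend on $\vartheta$. If we fix $\vartheta$ small and then
$\sigma_0$ large, this is a contradiction.

Hence $\|V(\kappa_0)\|<e^{-\vartheta\sigma/8}$. Take $\lambda=\vartheta/16$ and
$b=(\lambda/\gamma)^{1/2}\le1/8$. On $\Omega_b$ we have $\zeta=1$ and
$\varphi\le\lambda\sigma$, and \eqref{decay} follows.

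\medskip\noindent\emph{Step 3. Inversion.}
Put $\hat\tau=\tau/\eta^2\ge1/N$ and $\sigma=\lambda/2\hat\tau$, so that
$\sigma\le N/6$. If $\sigma<\sigma_0$, the conclusion is trivial for small $c$.
Assume therefore that $\sigma\ge\sigma_0$. We apply the regularization
\eqref{gauss} in the variable $s$. Fourier inversion gives
\[
(\chi U)^{\hat\tau}(s)=\frac1{2\pi}\int_\R
e^{\kappa s+\hat\tau\kappa^2}v(\kappa)\,d\omega,\qquad\kappa=\sigma+i\omega .
\]
Let $|s|\le g:=\lambda/4$. Then
$|e^{\kappa s+\hat\tau\kappa^2}|\le e^{3\lambda\sigma/4-\hat\tau\omega^2}$. We
use \eqref{decay} for $|\omega|\le2\sigma$ and \eqref{vG} for
$|\omega|>2\sigma$, and obtain
\[
\|(\chi U)^{\hat\tau}(s)\|_{L^2(\Omega_b)}
\le Ce^{3\lambda\sigma/4}\big(\sigma e^{-\lambda\sigma}+e^{-2\lambda\sigma}\big)
\le Ce^{-\lambda\sigma/8}.
\]
Also $|((1-\chi)U)^{\hat\tau}(s)|\le e^{-1/(64\hat\tau)}$, as in \eqref{tail}.
Hence $\|U^{\hat\tau}(s)\|_{L^2(\Omega_b)}\le Ce^{-c/\hat\tau}$. The function
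$U^{\hat\tau}(s,\xi)=u^\tau(Y(r)+\eta s,\xi)$ is $C$-Lipschitz in $\xi$. Apply
Lemma \ref{lift}(2) at a lift of $x_0$ with $r=2$. The conclusion now follows
from \eqref{pref}.
\end{proof}

\subsection{Steep fronts}

Far from the characteristic direction a cruder step is enough. It is a form of
Robbiano's argument \cite{Rob}. We prove the three-sphere inequality it needs
with the frequency function of \cite{GL}.

\begin{proposition}\label{steep}
There are $C_*\ge1$ and $c>0$, depending only on $n$, with the following
property. Let $0<h\le h_0$, $d(q,x_0)=2h$, $L\ge C_*h$ and $N>0$. If $u$ is an
admissible wave and $|u|\le2e^{-N}$ on $(t-L,t+L)\times B(q,h)$, then
$|u^\tau(t,x_0)|\le2e^{-cL^2/\tau}$ for $\tau\ge L^2/N$.
\end{proposition}

\begin{proof}
Pass to the lifted ball at scale $h$. The function $Z(s,\xi)=u^\tau(t+is,\xi)$
is harmonic on $\R\times\tilde B$. Let $\rho=(s^2+r^2)^{1/2}$. By \eqref{gauss}
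and \eqref{tail},
\begin{equation}\label{Z}
|Z|,|\nabla Z|\le3e^{4/\tau}\ \text{ for }\rho\le4,\qquad
|Z|\le3e^{4/\tau}e^{-L^2/4\tau}\ \text{ for }\rho\le1 .
\end{equation}
Let $\mathcal B_\rho$ be the ball of radius $\rho$ about the origin, and put
\[
I(\rho)=\int_{\p\mathcal B_\rho}|Z|^2,\qquad
F(\rho)=\int_{\mathcal B_\rho}|\nabla Z|^2
=\re\int_{\p\mathcal B_\rho}\bar Z\,\p_\rho Z .
\]
By Lemma \ref{lift}, the field $\mathbf x=\rho\nabla\rho$ satisfies
$|\nabla\mathbf x|\le C$. For $1\le\rho\le4$ it follows that the spheres
$\p\mathcal B_\rho$ have bounded area and that $I'=2F+O(I)$. Moreover
\[
\dv\big(|\nabla Z|^2\mathbf x-2\re((\mathbf x\bar Z)\nabla Z)\big)
=O(|\nabla Z|^2).
\]
Integrating this over $\mathcal B_\rho$ gives
\[
F'\ge2\int_{\p\mathcal B_\rho}|\p_\rho Z|^2-CF\ge2F^2/I-CF .
\]
Here we may assume that $Z$ is not constant, so that $I$ and $F$ are positive by
elliptic unique continuation. Thus $(\log(F/I))'\ge-C$ on $[1,4]$. For
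$1\le\rho\le3$ we get
\[
\log\frac{I(\rho)}{I(1)}\le C\frac{F(\rho)}{I(\rho)}+C,\qquad
\log\frac{I(4)}{I(\rho)}\ge c\frac{F(\rho)}{I(\rho)}-C .
\]
Hence $I(\rho)\le CI(1)^\theta I(4)^{1-\theta}$ for some
$\theta=\theta(n)\in(0,1)$. Integrate over $1<\rho<3$, and use \eqref{Z} and
Lemma \ref{lift}(2). This yields
\[
|u^\tau(t,x_0)|^{n+3}\le C\exp\big((4(n+3)-\theta L^2/2)/\tau\big).
\]
Take $C_*^2=16(n+3)/\theta$ and apply \eqref{pref}.
\end{proof}

\subsection{Proof of Theorem \ref{uc}}

Put $\eta_*=10C_*$ and $m=10\eta_*$. For $\theta>0$ and $0<\rho<T$ define
\[
w_\theta(\rho)=\theta\rho\,(T-\rho)^{-m}e^{\rho/h_0},\qquad
Y_\theta(\rho)=T-\rho-w_\theta(\rho).
\]
As $\theta\to0$, the regions $|t|\le Y_\theta(d(p,x))$ exhaust the double cone
away from its axis. We have $w_\theta'=w_\theta/\ell$, where
\[
\frac1{\ell(\rho)}=\frac1\rho+\frac m{T-\rho}+\frac1{h_0}.
\]
Thus $\ell\le\min(\rho,(T-\rho)/m,h_0)$ and $|\ell'|\le1$.

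Let $c_0\in(0,1/4]$ be a constant to be chosen. We say that $P(\theta,\tau)$
holds if
\[
|u^\tau(t,x)|\le2\exp\big(-c_0w_\theta(\rho)^2/\tau\big)
\quad\text{whenever}\quad \rho=d(p,x)\in(0,T),\quad|t|\le Y_\theta(\rho).
\]

\begin{lemma}\label{step}
There are $c_0$ and $g_0\in(0,1)$, depending only on $n$, such that
$P(\theta,\tau)$ implies $P\big((1-g_0)\theta,(1+9/c_0)\tau\big)$.
\end{lemma}

\begin{proof}
Let $g$ be given by Proposition \ref{front} with $K=\eta_*$, and put
$g_0=\min(1/100,g/10)$. Fix $x_0$ with $\rho_0=d(p,x_0)\in(0,T)$, and write
\[
w_0=w_\theta(\rho_0),\qquad \ell_0=\ell(\rho_0),\qquad
\eta=w_0/\ell_0,\qquad h=\ell_0/10 .
\]
Let $|t|\le Y_{(1-g_0)\theta}(\rho_0)=Y_\theta(\rho_0)+g_0w_0$. Reversing time
if necessary, we assume $t\ge0$.

For $|\rho-\rho_0|\le5h$ we have $\ell_0/2\le\ell\le3\ell_0/2$. Since
$w_\theta''=w_\theta(1-\ell')/\ell^2$, it follows that
\begin{equation}\label{w}
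w_0/3\le w_\theta\le3w_0,\qquad \eta/5\le w_\theta'\le6\eta,\qquad
|w_\theta''|\le3\eta/h .
\end{equation}
Choose $q$ on a shortest path from $p$ to $x_0$, with $d(q,x_0)=2h$. For
$x=\exp_q\xi$ with $|\xi|\le3h$,
\[
\rho_0-5h\le d(p,x)\le\rho_0-2h+|\xi| .
\]
The function $Y_\theta$ is decreasing. So $P(\theta,\tau)$ shows that the
admissible wave $u_1=u^\tau$ satisfies
\begin{equation}\label{known}
|u_1(s,\exp_q\xi)|\le2e^{-N}\quad\text{for}\quad|\xi|\le3h,\quad
|s|\le Y(|\xi|),
\end{equation}
where $N=c_0w_0^2/9\tau$ and $Y(r)=Y_\theta(\rho_0-2h+r)$. Put
$\tau'=9\tau/c_0=w_0^2/N$. We show that
\begin{equation}\label{gain}
|u_1^{\tau'}(t,x_0)|\le2\exp(-c_1w_0^2/\tau'),
\end{equation}
where $c_1=c_1(n)>0$ does not depend on $c_0$.

\emph{Case $\eta\ge\eta_*$.} By \eqref{w}, for $r\le h$ we have
\[
Y(r)\ge Y_\theta(\rho_0)+h\eta/5=Y_\theta(\rho_0)+w_0/50\ge t+w_0/100 .
\]
Put $L=w_0/100=\eta h/10\ge C_*h$. By \eqref{known}, Proposition \ref{steep}
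applies to $u_1$ and gives \eqref{gain}.

\emph{Case $\eta<\eta_*$.} Now $w_0\le\eta_*(T-\rho_0)/m=(T-\rho_0)/10$, and
also $h\le(T-\rho_0)/10$. Put $L=\eta h=w_0/10$. On $[h,3h]$ we have
$Y\ge T-\rho_0-h-3w_0\ge L$. Hence \eqref{known} holds for
$Y(|\xi|)-L\le s\le Y(|\xi|)$. By \eqref{w}, Proposition \ref{front} applies to
$u_1$ and gives \eqref{gain} if $|t-Y_\theta(\rho_0)|\le gL$. Since
$g_0w_0\le gL$, the only other possibility is $0\le t<Y_\theta(\rho_0)-gL$. Then
$|u_1(\cdot,x_0)|\le2e^{-N}$ on $(t-gL,t+gL)$, and \eqref{gain} follows from
\eqref{tail} and \eqref{pref}.

Finally take $c_0=\min(c_1,1/4)$. Since $u_1^{\tau'}=u^{\tau+\tau'}$ and
$w_{(1-g_0)\theta}(\rho_0)\le w_0$, the lemma follows from \eqref{gain}.
\end{proof}

Put $\theta_0=T^{m+1}/\e$. Then $Y_{\theta_0}(\rho)<0$ for $\rho\ge\e$. For
$\rho<\e$, the condition $|t|\le Y_{\theta_0}(\rho)$ implies
$T-|t|\ge w_{\theta_0}(\rho)$. Hence the hypothesis on $u$ and \eqref{tail} show
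that $P(\theta_0,\tau_0)$ holds for every $\tau_0\ge T^2/|\log\delta|$.

Let $j$ be the least integer such that
\[
\theta:=(1-g_0)^j\theta_0\le\theta_*:=\e^{m+1}T^{-1}e^{-T/h_0}.
\]
Since $\theta_0/\theta_*=(T/\e)^{m+2}e^{T/h_0}$, we have
$(1+9/c_0)^j\le C\e^{-a_1}$ with $a_1=a_1(n)$. Applying Lemma \ref{step} $j$
times, we get $P(\theta,\tau)$ for every $\tau\ge C\e^{-a_1}/|\log\delta|$. For
$\e\le\rho\le T-\e$ we have
\[
c\,\e^{m+2}\le w_\theta(\rho)\le\e .
\]
This proves \eqref{ucest} for $d(p,x)\ge\e$, with any integer
$a\ge\max(a_1,2m+4)$. For $d(p,x)<\e$, the estimate follows from \eqref{tail}
with $L=\e$.

For the last assertion of the theorem we may assume that $\e$ is small. Take
$\tau=\e^{a+1}$ in \eqref{ucest}. Then $|u|\le\tau+2e^{-1/(C\e)}\le C\e$ where
$|t|+d(p,x)\le T-\e$. The bounds on $\p_tu$ and $\nabla u$ extend this to the
whole cone. \qed

\section{From the heat data to a transfer operator}\label{s4}

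In this section and in Section \ref{s51}, $M,M'\in\CC$ are manifolds satisfying
the hypotheses of Theorem \ref{main}. Functions are real valued, and constants
depend only on $n,\Lambda,R,D$. Let $a$ be as in Theorem \ref{uc}. Let $\e$ be
the reciprocal of an integer, and assume that
\begin{equation}\label{eps}
\e\le c\,r_0,\qquad |\log\delta|\ge\e^{-2a-11},
\end{equation}
where $c$ is a sufficiently small constant. We put
\[
\tau=\e^{a+5},\qquad \tau_0=\e^{2a+9},\qquad J=\e^{-2a-10},\qquad
\theta=\tau_0/2J .
\]
A quantity is called
\begin{itemize}
\item \emph{moderate} if its size is at most $\e^{-C}$;
\item \emph{negligible} if its size is at most $\e^{-C}\exp(-\e^{-4})$;
\item \emph{tiny} if its size is at most $\e^{-C}\exp(-\e^{-2a-6})$.
\end{itemize}
A function is called moderate if its $L^2$ norm is moderate.

\subsection{Construction of the operator}

By \eqref{data} and the bound on $\p_tH$,
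\begin{equation}\label{alltimes}
|H(z_i,z_j,s)-H'(z_i',z_j',s)|\le\delta^{1/2}\le e^{-J/2\e}
\quad\text{for }\tau_0\le s\le1 .
\end{equation}
Lemma \ref{dist} then gives
\begin{equation}\label{localiso}
|d(z_i,z_j)-d'(z_i',z_j')|\le C_1\e\quad\text{for all }i,j .
\end{equation}
Choose maximal $e^{-J}$-separated subsets of $\{z_i\}$ and of $\{z_i'\}$. Let
$\cA$ consist of their indices and the index $0$. Then $|\cA|\le Ce^{nJ}$. Every
point of $B(p,r_0)$ is within $2e^{-J}$ of some $z_i$ with $i\in\cA$, and
likewise in $M'$.

\begin{proposition}\label{transfer}
There is a linear map $W:L^2(M)\to L^2(M')$ with $\|W\|\le1$ and the following
property. Let $|s|\le D+1$, $\sigma\in\{0,\e^3+2\tau\}$ and
$\Theta(\lambda)=\cos(s\sqrt\lambda)e^{-\sigma\lambda}$. For $i\in\cA$ put
$f=\Theta(\Delta)k_{z_i}^{\tau_0}$ and $f'=\Theta(\Delta')k_{z_i'}^{\tau_0}$.
Then $\|Wf-f'\|_2$ and $\|W^*f'-f\|_2$ are tiny.
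\end{proposition}

\begin{proof}
Consider the Euclidean space with an orthonormal basis indexed by the pairs
$(i,l)$, where $i\in\cA$, $l\in\Z$ and $\tau_0\le l\theta\le1/2$. Let $K$ and
$K'$ be the linear maps that send the basis vector $(i,l)$ to
$k_{z_i}^{l\theta}$ and to $k_{z_i'}^{l\theta}$. The entries of $K^*K$ are
$H(z_i,z_j,(l+l')\theta)$. The dimension is at most $Ce^{nJ}/\theta$, so
\eqref{alltimes} gives $\|K^*K-K'^*K'\|\le e^{-10J}$.

Take polar decompositions $K=V|K|$ and $K'=V'|K'|$, and put $W=V'V^*$. Then
$\|W\|\le1$, $WK=V'|K|$ and $W^*K'=V|K'|$. Positive semidefinite matrices
satisfy $\|A^{1/2}-B^{1/2}\|\le\|A-B\|^{1/2}$. Hence
\begin{equation}\label{WK}
\|WK-K'\|\le e^{-5J},\qquad \|W^*K'-K\|\le e^{-5J}.
\end{equation}

It remains to approximate $f$ and $f'$ by the same combination of heat kernels.
The function
\[
\Phi(y)=\cos\Big(s\sqrt{-\theta^{-1}\log(1-y)}\Big)
\]
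is holomorphic in the unit disc. Since $\theta^{-1}=2\e J^2$, it is bounded by
$e^{J/10}$ for $|y|\le3/4$. So its $l$-th Taylor coefficient is at most
$e^{J/10}(4/3)^l$ in absolute value. Let $\Pi$ be its Taylor polynomial of
degree $J$. For $0\le y\le\frac12$ we sum the tail of the series. For
$\frac12\le y<1$ we use $|\Phi|\le1$ and $(1-y)^J\le2^{-J}$. In both cases
\[
(1-y)^J|\Phi(y)-\Pi(y)|\le5e^{J/10}(2/3)^J\le5e^{-3J/10}.
\]
Write $\Pi(y)=\sum_{l=0}^Jc_l(1-y)^l$. Then $\sum|c_l|\le e^{2J}$. Substitute
$y=1-e^{-\theta\lambda}$, so that $\Phi(y)=\cos(s\sqrt\lambda)$ and
$(1-y)^J=e^{-\tau_0\lambda/2}$. The spectral theorem gives
\[
\Big\|f-\sum_{l=0}^Jc_l\,k_{z_i}^{\tau_0+\sigma+l\theta}\Big\|_2
\le5e^{-3J/10}\|k_{z_i}^{\tau_0/2}\|_2 ,
\]
which is tiny. The same holds for $f'$, with the same coefficients. The times
$\tau_0+\sigma+l\theta$ are multiples of $\theta$ in $[\tau_0,1/2]$, so the
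claim follows from \eqref{WK}.
\end{proof}

\subsection{Functions with the same observed wave}

For $f\in L^2(M)$ put
\[
\cU f(s,x)=\cos(s\sqrt\Delta)e^{-\tau_0\Delta}f(x)
=\langle f,\cos(s\sqrt\Delta)k_x^{\tau_0}\rangle ,
\]
and define $\cU'$ on $M'$ in the same way. We write $f\sim f'$ if
$\cU f(s,z_i)-\cU'f'(s,z_i')$ is tiny for all $i\in\cA$ and $|s|\le D+1$. By
Proposition \ref{transfer}, for moderate $f$ and $f'$ and
$\sigma\in\{0,\e^3+2\tau\}$,
\begin{equation}\label{sim}
e^{-\sigma\Delta}f\sim e^{-\sigma\Delta'}Wf,\qquad
e^{-\sigma\Delta}W^*f'\sim e^{-\sigma\Delta'}f' .
\end{equation}
From now on $E=e^{-\tau\Delta}$ and $E'=e^{-\tau\Delta'}$.

\begin{lemma}\label{vanish}
Let $f'\in L^2(M')$ be moderate, $B'(z,\e)\subset B'(p',r_0)$ and
$\e<T\le D+1$. Suppose that $\cU'f'(s,z_j')$ is tiny for $|s|\le T$ and all
$j\in\cA$ with $d'(z,z_j')<2\e$. Then $E'f'(x')$ is negligible whenever
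$d'(z,x')\le T-\e$.

In particular, if $f\sim f_1'$ and $f\sim f_2'$ with $f_1',f_2'$ moderate, then
$E'(f_1'-f_2')$ is negligible everywhere on $M'$. The same statements hold with
$M$ and $M'$ interchanged.
\end{lemma}

\begin{proof}
For a suitable $C$, the wave $u=\e^C\cU'f'$ is admissible. It is $1$-Lipschitz
in space, and each point of $B'(z,\e)$ is within $2e^{-J}$ of one of the points
$z_j'$ above. Hence
\[
|u|\le\delta_1:=\exp(-\tfrac12\e^{-2a-6})\quad\text{on }(-T,T)\times B'(z,\e).
\]
For small $\e$ we have $\tau-\tau_0\ge\tau/2\ge C\e^{-a}/|\log\delta_1|$, with
$C$ as in Theorem \ref{uc}. That theorem gives
\[
\e^C|E'f'(x')|=|u^{\tau-\tau_0}(0,x')|\le2\exp(-\e^{-5}/C).
\]
For the second statement take $z=p'$ and $T=D+1$.
\end{proof}

\section{Stability of the inverse problem}\label{s5}

\subsection{Construction of the approximations}\label{s51}

Define
\[
G(x,x')=\langle Wk_x^\tau,k_{x'}^\tau\rangle,\qquad x\in M,\quad x'\in M'.
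\]
This is the kernel of $E'WE$, and it is moderate by \eqref{upper}. Let
$\cA_0=\{i\in\cA:d(p,z_i)<3r_0/4\}$. By \eqref{localiso} and \eqref{eps}, for
$i\in\cA_0$ the $\e$-balls about $z_i$ and $z_i'$ lie in $B(p,r_0)$ and
$B'(p',r_0)$. For the same reason, every point of the closed ball of radius
$r_0/2$ about $p$ is within $\e$ of some $z_i$ with $i\in\cA_0$, and likewise in
$M'$. Consider the closed relation
\[
\cR=\big\{(x,x')\in M\times M':\
|d(x,z_i)-d'(x',z_i')|\le(C_1+5)\e\ \text{ for all }i\in\cA_0\big\}.
\]
It contains $(p,p')$ by \eqref{localiso}.

\begin{lemma}\label{kernel}
The following hold up to negligible errors.
\begin{enumerate}
\item[(1)] $\int G(x,x')\,d\mu(x)=1$ and $\int G(x,x')\,d\mu'(x')=1$.
\item[(2)] $\iint G(x,x')H(x,y,\e^3)G(y,y')\,d\mu(x)d\mu(y)=H'(x',y',\e^3+4\tau)$,
and likewise with $M$ and $M'$ interchanged.
\item[(3)] $G(x,x')=0$ for $(x,x')\notin\cR$.
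\end{enumerate}
\end{lemma}

\begin{proof}
In each part it is enough to treat one of two symmetric statements. The other
follows by replacing $W$ with $W^*$.

(1) We have $1\sim1$, and $1\sim W1$ by \eqref{sim}. Lemma \ref{vanish} shows
that $E'W1-1$ is negligible, and $E'W1(x')=\int G(x,x')\,d\mu(x)$.

(2) Let $f'=k_{y'}^\tau$, $\sigma=\e^3+2\tau$ and $f=e^{-\sigma\Delta}W^*f'$. By
\eqref{sim}, $f\sim Wf$ and $f\sim e^{-\sigma\Delta'}f'$. So $E'Wf(x')$ and
$E'e^{-\sigma\Delta'}f'(x')$ differ by a negligible amount. These are the two
sides of (2).

(3) Suppose that $d'(x',z_i')<d(x,z_i)-(C_1+5)\e$ for some $i\in\cA_0$. Put
$T=d(x,z_i)-(C_1+4)\e$, so that $d'(x',z_i')<T-\e$. Let $f$ equal $k_x^\tau$ on
$B(x,\e)$ and zero elsewhere. By \eqref{upper}, $\|k_x^\tau-f\|_2$ is
negligible. So it is enough to show that $E'Wf(x')$ is negligible.

Let $|s|\le T$, and let $j\in\cA$ satisfy $d'(z_i',z_j')<2\e$. Then
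$d(z_i,z_j)<(C_1+2)\e$ by \eqref{localiso}. By finite propagation speed,
$\cos(s\sqrt\Delta)f$ vanishes on $B(z_j,\e)$. Hence, by \eqref{upper},
\[
|\cU f(s,z_j)|\le C\tau_0^{-n/2}e^{-\e^2/5\tau_0}\|f\|_2 ,
\]
which is tiny. Since $f\sim Wf$, the value $\cU'Wf(s,z_j')$ is also tiny. Now
apply Lemma \ref{vanish} to $Wf$ with $z=z_i'$.
\end{proof}

\begin{lemma}\label{corr}
Put $\e_1=(\e/r_0)^{1/2}$.
\begin{enumerate}
\item[(1)] The relation $\cR$ projects onto $M$ and onto $M'$.
\item[(2)] If $(x,x'),(y,y')\in\cR$, then $|d(x,y)-d'(x',y')|\le C\e_1$.
\item[(3)] If $A\subset M$ is closed and $\cR(A)$ is the set of points related to
a point of $A$, then $\mu(A)\le\mu'(\cR(A))+\e$. The same holds with $M$ and
$M'$ interchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from parts (1) and (3) of Lemma \ref{kernel}.

(2) Suppose first that $x$ and $x_1$ are related to the same point of $M'$. Then
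$|d(x,z)-d(x_1,z)|\le C\e$ whenever $d(p,z)\le r_0/2$. So $d(x,x_1)\le C\e_1$ by
Lemma \ref{inj}. The same holds in $M'$.

Now let $(x,x'),(y,y')\in\cR$. Choose $x_1$ and $y_1$ that maximize
$H(x_1,y_1,\e^3)$ subject to $(x_1,x'),(y_1,y')\in\cR$. Parts (2) and (3) of
Lemma \ref{kernel} give
\[
H'(x',y',\e^3+4\tau)\le\e^{-C}\big(H(x_1,y_1,\e^3)+e^{-\e^{-4}}\big).
\]
By Lemma \ref{dist}, $d(x_1,y_1)\le d'(x',y')+C_1\e$. Hence
$d(x,y)\le d'(x',y')+C\e_1$. The reverse inequality is proved in the same way.

(3) Let $F=E'WE\mathbf 1_A=\int_AG(x,\cdot)\,d\mu(x)$. Since $E'WE$ is a
contraction, $\|F\|_2\le\mu(A)^{1/2}$. By Lemma \ref{kernel}, $F$ is negligible
outside $\cR(A)$, and $\int F\,d\mu'-\mu(A)$ is negligible. Therefore
\[
\mu(A)\le\int_{\cR(A)}F\,d\mu'+\frac\e2
\le\mu(A)^{1/2}\mu'(\cR(A))^{1/2}+\frac\e2
\le\frac{\mu(A)+\mu'(\cR(A))+\e}2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

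Assume first that $X=M$ and $X'=M'$ are manifolds in $\CC$, and that \eqref{eps}
holds. Divide $M$ into finitely many nonempty Borel sets of diameter at most
$\e$. In each set choose a point $x$, choose $x'$ with $(x,x')\in\cR$, and let
$\psi$ take the value $x'$ on that set.

By Lemma \ref{corr}(2), $d'(\psi(y),y')\le C\e_1$ for every $(y,y')\in\cR$.
Together with parts (1) and (2) of that lemma, this shows that $\psi$ changes
distances by at most $C\e_1$, has $C\e_1$-dense image, and satisfies
$d'(\psi(p),p')\le C\e_1$. Let $A'\subset M'$ be a Borel set, and let $A$ be the
closure of $\psi^{-1}(A')$. Then $\cR(A)\subset(A')^{C\e_1}$, so Lemma
\ref{corr}(3) gives
\[
\mu(\psi^{-1}(A'))\le\mu'\big((A')^{C\e_1}\big)+\e .
\]
Thus $\psi$ is $C\e_1$-good. A map in the other direction is constructed in the
same way, and so $d_{pmGH}(M,M')\le C(\e/r_0)^{1/2}$.

Now let $1/\e$ be the integer part of $|\log\delta|^{1/(2a+11)}$, and put
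$\alpha=1/(4a+22)$. If $\e\le cr_0$, we obtain \eqref{mainest}. If $\e>cr_0$, or
if the integer part is zero, then $r_0^{-1/2}|\log\delta|^{-\alpha}$ is bounded
below. In that case \eqref{mainest} follows from the trivial bound
$d_{pmGH}\le D+1$.

For general $X,X'\in\overline\CC$ we may assume $\delta\le1/4$. Take manifolds
$M_k\to X$ and $M_k'\to X'$ in $\CC$. Choose points in them converging to the
$z_i$ and $z_i'$, with the base points corresponding to $i=0$. There are
finitely many points and times, and the heat kernels converge. So for large $k$
the pair $M_k,M_k'$ satisfies the hypotheses with $2\delta$ and $r_0/2$ in place
of $\delta$ and $r_0$. A composition of an $\e$-good map and an $\e'$-good map
is $C(\e+\e')$-good with an absolute constant $C$; see \cite[Section 2.2]{KLLY}.
Letting $k\to\infty$ proves \eqref{mainest}. \qed

\subsection{Proof of Corollary \ref{spec}}

We may assume that $\delta$ is small. Let $\delta^{1/2n}\le t\le1$, and put
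$f_j=e^{-\lambda_jt/2}\phi_j$, so that $H(x,y,t)=\sum_jf_j(x)f_j(y)$. By
\eqref{upper}, $|f_j|\le Ct^{-n/4}$. Hence
$|f_j(z_i)-f_j'(z_i')|\le C\delta t^{-n/4}$ for $j\le1/\delta$. Let $j_0$ be the
integer part of $\delta^{-1/2}$. At corresponding sample points, the sums over
$j\le j_0$ for $M$ and $M'$ differ by at most
$C\delta^{1/2}t^{-n/2}\le C\delta^{1/4}$.

The bound $\sum_je^{-\lambda_js}\le Cs^{-n/2}$ for $s\le1$ gives
$\lambda_{j_0}\ge c\delta^{-1/n}$. So the sum over $j>j_0$ is at most
$Ce^{-\lambda_{j_0}t/2}t^{-n/2}\le C\delta$, and likewise on $M'$. Theorem
\ref{main} therefore applies with $C\delta^{1/2n}$ in place of $\delta$. \qed

\section{Optimality of the logarithmic rate}\label{s6}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $k$ be large and let $\mathbb T=\R^{n-1}/k^{-1}\Z^{n-1}$. For
$\theta\in\{0,1/2k\}$, let $M_\theta$ be the quotient of $\R\times\mathbb T$ by
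the translation $(x,y)\mapsto(x+D,y+\theta e_1)$, with base point $(0,0)$. In
both tori, the ball of radius $r_0$ about the base point is the same subset of
$(-D/4,D/4)\times\mathbb T$. The heat kernel of $M_\theta$ at $(x,y)$ and
$(\tilde x,\tilde y)$ is
\[
\frac D{\sqrt{4\pi t}}\sum_{m\in\Z}\sum_{j\in\Z^{n-1}}
\exp\Big(-\frac{(x-\tilde x+mD)^2}{4t}-4\pi^2k^2|j|^2t
+2\pi ik\big(j\cdot(y-\tilde y)+j_1m\theta\big)\Big).
\]
The terms with $m=0$ or $j=0$ do not depend on $\theta$. For the other terms,
$|x-\tilde x+mD|\ge|m|D/2$ on the ball, and
\[
\frac{m^2D^2}{16t}+4\pi^2k^2|j|^2t\ge\frac{D^2}{32t}+\frac\pi2Dk|m||j| .
\]
So the two heat kernels differ by at most $Ce^{-ck}$ on the ball, for all $t>0$.

Each $M_\theta$ is the product of a two-dimensional torus and $n-2$ circles of
length $1/k$. For $\theta=0$, the squared diameter of the two-dimensional factor
is $D^2/4+1/(4k^2)$. For $\theta=1/2k$, its diameter is the circumradius of the
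isosceles triangle with base $1/k$ and height $D$. The square of this is
\[
\Big(\frac D2+\frac1{8Dk^2}\Big)^2=\frac{D^2}4+\frac1{8k^2}+O(k^{-4}).
\]
Hence both tori have diameter at most $D$, and their diameters differ by at
least $ck^{-2}$. By Definition \ref{def-d}, $d_{pmGH}$ is at least the
difference of the diameters. It remains to take $k=C|\log\delta|$ with $C$
large.
\end{proof}

\end{document}
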